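\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Aone}{{\mathbb A^1}}\newcommand{\Gm}{{\mathbb G_m}}
\newcommand{\cO}{\mathcal O}\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}\newcommand{\cD}{\mathcal D}\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}\newcommand{\fX}{\mathfrak X}
\newcommand{\sD}{\mathsf D}\newcommand{\sA}{\mathsf A}\newcommand{\sB}{\mathsf B}
\newcommand{\sK}{\mathsf K}\newcommand{\sT}{\mathsf T}\newcommand{\sP}{\mathsf P}
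\newcommand{\sQ}{\mathsf Q}
\DeclareMathOperator{\Bun}{Bun}\DeclareMathOperator{\Loc}{Loc}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\QCoh}{QCoh}\DeclareMathOperator{\Perf}{Perf}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\IndCoh}{IndCoh}\DeclareMathOperator{\ind}{ind}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hilb}{Hilb}\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Vect}{Vect}\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\coeff}{coeff}\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Quantum geometric Langlands at all levels]{Quantum geometric Langlands correspondence at all levels: the $\GL_N$ case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the de Rham quantum geometric Langlands equivalence for $\GL_N$ over $\CC$ at every nonzero level, including the rational ones, for curves of genus $g$ with $(N-1)(g-1)\ge3$. That is, the full categories of twisted $\cD$-modules on $\Bun_N$ at levels $c$ and $-1/c$ are equivalent. It follows that at every rational level this category is equivalent to the category of ind-coherent sheaves with nilpotent singular support on the stack of local systems.

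The proof quantizes Arinkin's Poincar\'e sheaf to a coherent $\cD$-module. We show that this kernel is invertible at irrational levels and at all but finitely many positive rational levels. The remaining levels are reached through the relations in the modular group.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $C$ be a smooth connected complex projective curve of genus $g$, and let $\Bun$ be the stack of rank $N$ vector bundles on $C$. The geometric Langlands equivalence describes $\cD$-modules on $\Bun$ by sheaves on the stack $\Loc$ of rank $N$ de Rham local systems. It is expected to be one member of a family of equivalences, indexed by a level $c$, in which both sides are categories of twisted $\cD$-modules. All members of the family should have the same classical limit, the autoduality of the Hitchin fibration.

Travkin \cite{Tr} turned this expectation into a proof in characteristic $p$, for levels outside $\mathbb F_p$ and over the locus of smooth spectral curves. Here we pass from the classical limit to the quantum equivalence in characteristic $0$. One can no longer localize over the Hitchin base, so all spectral curves have to be treated at once. In return we obtain the whole categories, at every level.

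\subsection{The conjecture}
Fix a theta characteristic $\omega^{1/2}$ on $C$ and let $\cL$ be the line bundle on $\Bun$ with fibers $\det R\Gamma(C,E\otimes\omega^{1/2})$. For $c\in\CC$ let $\cD_c$ be the sheaf of differential operators twisted by $\cL^{-c}\otimes\omega_{\Bun}^{1/2}$, and let $\sD_c(\Bun)$ be the cocomplete DG category of all left $\cD_c$-modules. Thus $c=0$ is the critical level, and tensoring by $\cL^{-1}$ identifies $\sD_c(\Bun)$ with $\sD_{c+1}(\Bun)$.

The quantum geometric Langlands conjecture goes back to Drinfeld, Feigin and Stoyanovsky; see \cite{St,Ga1} and \cite[Conjecture 1]{Bo2}. For $\GL_N$ it predicts that
\[
\sD_c(\Bun)\simeq\sD_{-1/c}(\Bun),\qquad c\ne0 .
\]

\subsection{Earlier results}
The case $N=1$ belongs to the theory of Polishchuk and Rothstein \cite{PR}. The limiting case $c=0$ is the equivalence $\sD_0(\Bun)\simeq\IndCoh_{\mathrm{Nilp}}(\Loc)$ proved in \cite{GLC}. In characteristic $p$, versions over open parts of the Hitchin base are proved in \cite{BB,CZ,Gr} for $c=0$ and in \cite{Tr} for $c\notin\mathbb F_p$. The recent preprint \cite{OAI} proves the conjecture for all simple groups and all $c\in\CC\setminus\QQ$.

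Rational levels are different. For irrational $c$ the category $\sD_c(\Bun)$ is unchanged by restriction to a suitable quasi-compact open substack, and this is the starting point of \cite{OAI}. For rational $c$ infinitely many Harder--Narasimhan strata carry nonzero objects. These are the levels of the metaplectic theory \cite{GL}. At such levels Bogdanova proved the non-vanishing of Whittaker coefficients of cuspidal objects for adjoint groups \cite{Bo1}. In the Betti setting there is a quantum Langlands functor \cite{Bo2} and a spectral action \cite{Pa}. To our knowledge the equivalence itself was open at rational levels for $N\ge2$ and $g\ge2$.

\subsection{Main result}
Throughout the paper we assume that
\begin{equation}\label{eq:ass}
(N-1)(g-1)\ge3 .
\end{equation}
This covers all $N\ge 2$ and $g\ge2$ except $(N,g)=(2,2),(2,3),(3,2)$.

\begin{thm}\label{thm:main}
For every $c\in\CC^\times$ there is an equivalence of DG categories $\sD_c(\Bun)\simeq\sD_{-1/c}(\Bun)$.
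\end{thm}

The Euclidean algorithm and \cite{GLC} now give a spectral description of all the metaplectic categories. This is the only place where \cite{GLC} is used.

\begin{cor}
For every $c\in\QQ$ there is an equivalence $\sD_c(\Bun)\simeq\IndCoh_{\mathrm{Nilp}}(\Loc)$.
\end{cor}

Theorem \ref{thm:main} is deduced from a statement about a specific kernel. We write $\sA^\vee$ for the dual of a compactly generated category $\sA$. Fractions $a/b$ are always in lowest terms with $a,b>0$.

\begin{thm}\label{thm:kernel}
There is an integer $a_1=a_1(C,N)$ with the following property. If $c\notin\QQ$, or if $c=a/b$ with $\max(a,b)\ge a_1$, then the quantization of the Poincar\'e sheaf constructed in Theorem \ref{thm:quant} induces an equivalence
\[
\sD_{1/c}(\Bun)^\vee\simeq\sD_c(\Bun).
\]
\end{thm}

\subsection{The Poincar\'e sheaf}
Let $P$ be the Poincar\'e sheaf on the fiber square of the Higgs stack over the Hitchin base. Arinkin \cite{Ar} showed that it gives an equivalence over the locus of integral spectral curves. His formula for $P$ in terms of Hilbert schemes remains valid over non-reduced curves if one of the two Higgs fields is generically regular, as observed by Li \cite{Li} and Fang \cite{Fan}. We need no information about $P$ outside this locus.

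There are only two obstructions to quantizing $P$, and both are detected on a general Hitchin fiber. There they vanish because $P\otimes(\cL^{c}\boxtimes\cL^{1/c})$ is flat in the directions $(u,v)$ with $cu+v=0$. This is the characteristic $0$ counterpart of the additivity identity for extended curvature in \cite{Tr}. The link between quantization of line bundles and partial connections is from \cite{BGP}; for deformations of Fourier--Mukai kernels in general see \cite{ABP,To1}.

\subsection{Tautological complexes}
The quantum Langlands functor should exchange Whittaker--Poincar\'e series with localizations of Weyl modules \cite{Ga1}. The latter are the $\cD$-modules induced from tautological complexes on $\Bun$. We prove a classical form of this exchange (Theorem \ref{thm:classical}); compare \cite{PT,To2}. It shows that the classical counterparts of Poincar\'e series have no self-extensions of negative grade, so they can be quantized by deformation theory. No $W$-algebras or local equivalences are needed.

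Invertibility of the kernel then follows from two facts. The first is a resolution of the diagonal by tautological complexes, which is a relative of the Rankin--Selberg computation of \cite{Ly} and of the quotient property of localization in \cite{GLC}. The second is that the induced modules generate $\sD_c(\Bun)$ for most positive $c$. Both rest on Teleman's weight argument \cite{Te}. The formal scheme, in which a quotient property and a symmetric pairing produce a left and a right inverse, is also used in \cite{OAI}, with different inputs.

\subsection{The remaining levels}
To remove the dual and the exceptional set in Theorem \ref{thm:kernel}, we combine the maps $c\mapsto c+1$ and $c\mapsto 1/c$ with the observation that $\sD_{-c}(\Bun)$ can be recovered from the abstract category $\sD_c(\Bun)$. This takes the place of the miraculous duality of \cite{Ga2}.

\subsection{Further questions}
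The assumption \eqref{eq:ass} provides the codimension bounds for our extension arguments, and we do not treat the excluded cases or other groups. The equivalence of Theorem \ref{thm:main} is assembled from several instances of Theorem \ref{thm:kernel} and depends on choices. We do not prove that it is compatible with Hecke functors or Eisenstein series, and at irrational levels we do not compare it with the functor of \cite{OAI}.

\section{Twisted $\cD$-modules on $\Bun$}\label{sec:bun}

\subsection{Conventions}
Categories are $\CC$-linear DG categories and functors are derived. A \emph{localization} is a continuous functor with a continuous fully faithful right adjoint. Precomposition with a localization is fully faithful. If $F$ and $G\circ F$ are localizations and $G$ is continuous, then $G$ is a localization.

The symbol $\Gamma$ always denotes quasi-coherent cohomology, and $\ind$ is the left adjoint of the forgetful functor from $\cD_c$-modules to $\cO$-modules. For a quasi-compact open $U\subset\Bun$, the category $\sD_c(U)$ is compactly generated by the modules induced from perfect complexes. Its dual is $\sD_{-c}(U)$, restriction to a smaller open is dual to direct image, and the K\"unneth formula holds; see \cite{DG1}, and \cite[\S2]{OAI} for twists. We have $\sD_c(\Bun)=\lim_U\sD_c(U)$.

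Let $\Bun^d$ be the component of degree $d$. Scalar automorphisms act on $\cL|_{\Bun^d}$ with weight $d$ and trivially on $\omega_{\Bun}$. Hence $\sD_c(\Bun^d)=0$ unless $w=-cd$ is an integer, and then its objects have \emph{central weight} $w$ as $\cO$-modules.

Fix $x_0\in C$ and put $\lambda=\det E_{x_0}$. A \emph{tautological complex} is a perfect complex of the form
\[
V=R\Gamma(C,E\otimes L_1)\otimes\dots\otimes R\Gamma(C,E\otimes L_n)\otimes\lambda^{-k},
\]
where $n\ge0$, $k\in\ZZ$, and the $L_i$ are line bundles on $C$. Its central weight is $n-Nk$.

Let $\fX\to\Bun^d\times\Bun^d$ be the derived stack of maps $\varphi\colon E_1\to E_2$. It is the relative spectrum of $\Sym\RHom(E_1,E_2)^*$. Put $\delta=\lambda^{-1}\boxtimes\lambda$. As the degrees are equal, $\varphi$ is invertible exactly where the section $\det\varphi(x_0)$ of $\delta$ is nonzero. This open substack of $\fX$ is the diagonal copy of $\Bun^d$.

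\begin{lem}\label{lem:taut}
Let $U\subset\Bun^d$ be quasi-compact and open, and $G\in\QCoh(U)$. If $\Gamma(U,G\otimes V)=0$ for all tautological $V$, then $G=0$. Hence tautological complexes generate $\Perf(U)$ as a thick subcategory.
\end{lem}

\begin{proof}
External products of line bundles generate $\QCoh(C^n)$, so the direct image of $G\otimes E^{\boxtimes n}\otimes\lambda^{-k}$ to $C^n$ vanishes for all $n,k$. The kernel $\Sym^n\RHom(E_1,E_2)^*$ is a retract of $R\Gamma(C^n,(E_1\otimes E_2^*\otimes\omega[1])^{\boxtimes n})$. Therefore $G$ is killed by the kernel $\colim_k\Sym\RHom(E_1,E_2)^*\otimes\delta^k=\Delta_*\cO$.
\end{proof}

\subsection{Weights and local cohomology}\label{ss:weights}
We recall the argument of \cite[\S2]{Te}; see also \cite{HL}. Let $i\colon Y\to\mathcal Y$ be a locally closed embedding of smooth stacks, with $Y$ quasi-compact and with normal bundle $\cN$. Write $\Gamma_Y$ for cohomology with support in $Y$. In our examples $Y$ classifies filtered objects, $\gr\colon Y\to Z$ takes the associated graded object, and split filtrations give a section $Z\to Y$. A torus acts by automorphisms of all points of $Z$, scaling the graded pieces.

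Suppose that $i^*G$ has a finite filtration with quotients $\gr^*G_\alpha$. For perfect $G$ the filtration by weights is such. Filtering by the order of the pole, we see that $\Gamma_Y(G)$ has an exhaustive filtration whose quotients are shifts of
\begin{equation}\label{eq:loccoh}
\Gamma\bigl(Z,\;G_\alpha\otimes\det\cN|_Z\otimes\Sym^q\cN|_Z\otimes\gr_*\cO_Y\bigr),\qquad q\ge0 .
\end{equation}
Only weight zero contributes. So $\Gamma_Y(G)=0$ if some cocharacter has weights $\le0$ on $\cN|_Z$ and on $\gr_*\cO_Y$, and weights $<0$ on $(G\otimes\det\cN)|_Z$.

\subsection{A stratification}
We use the coarsening of the Harder--Narasimhan stratification due to Drinfeld and Gaitsgory \cite{DG2}. For $E\in\Bun^d$ let $\Pi_E$ be its Harder--Narasimhan polygon. Let $\widehat\Pi_E$ be the least concave majorant of $R\mapsto\Pi_E(R)-(g-1)R(N-R)$ on $\{0,\dots,N\}$. The \emph{strata} are the loci where $\widehat\Pi_E$ is constant. An upper bound on $\widehat\Pi_E$ defines a quasi-compact open union of strata.

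At a break $R$ of $\widehat\Pi_E$ the slope of $\Pi_E$ drops by more than $2g-2$. So $E$ has a canonical subbundle $E_{(R)}$ of rank $R$, with $\Hom(E_{(R)},E/E_{(R)})=0$ and $\Ext^1(E/E_{(R)},E_{(R)})=0$. Put $e_R=\deg E_{(R)}$. A stratum $Y$ is thus a smooth stack of filtered bundles, whose graded pieces $E_i$ have fixed ranks $N_i$, fixed degrees $d_i$, and strictly decreasing slopes. The map $Y\to Z$ is a unipotent gerbe, where $Z$ is the product of the open strata of the stacks $\Bun_{N_i}^{d_i}$. We have $\cN|_Z=\bigoplus_{i<j}\Ext^1(E_i,E_j)$. Only finitely many strata have all $e_R$ below a given bound.

For a break $R$, or for $R=N$, let $\varpi_R$ be the cocharacter that scales the graded pieces of $E_{(R)}$. Put $r=-\chi(E_{(R)},E/E_{(R)})$ and $r'=\chi(E/E_{(R)},E_{(R)})$. Then
\begin{equation}\label{eq:rr}
r-r'=(2g-2)R(N-R),
\end{equation}
and the $\varpi_R$-weights of $\cL$, $\omega_{\Bun}$ and $\det\cN$ are $e_R$, $r+r'$ and $-r$.

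If $\cM\in\sD_c(\Bun^d)$, then $i^*\cM$ is a twisted $\cD$-module on $Y$. It is therefore pulled back from $Z$, and its weight is that of the twisting. So $i^*\cM\otimes\det\cN$ has weight $-\xi_Y$, where $\xi_Y\in\CC^N$ is constant on the blocks of sizes $N_i$ and
\[
\langle\xi_Y,\varpi_R\rangle=c\,e_R+(g-1)R(N-R).
\]
From \eqref{eq:loccoh} we obtain:

\begin{lem}\label{lem:van}
Let $\cM\in\sD_c(\Bun^d)$ and let $G$ be a perfect complex.
\begin{enumerate}
\item If some $cd_i$ is not an integer, then $i^*\cM=0$.
\item Let $c$ be rational. If for some dominant block-constant $\gamma\in\QQ^N$ all $\gamma$-weights of $G|_Z$ are less than $\langle\xi_Y,\gamma\rangle$, then $\Gamma_Y(\cM\otimes G)=0$.
\end{enumerate}
\end{lem}

For irrational $c$, part (1) shows that $\sD_c(\Bun)=\sD_c(U)$, where $U$ is the open stratum of $\Bun^0$.

\subsection{Compact generators}

\begin{lem}\label{lem:detect}
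Let $Z$ be a smooth quotient stack of finite type. There are finitely many connected stabilizer groups $I_\alpha$, and coherent sheaves $G_{\alpha,\eta}$ on $Z$ indexed by the characters $\eta$ of $I_\alpha$, with the following property. Let $\cM\ne0$ be a $\cD$-module on $Z$, twisted by any complex combination of line bundles. Then for some $\alpha$ the twisting defines an integral character $\eta$ of $I_\alpha$, and $\Gamma(Z,\cM\otimes G_{\alpha,\eta})\ne0$.
\end{lem}

\begin{proof}
Stratify $Z$ so that each piece $Z_\alpha$ has a finite \'etale cover $\nu\colon BI_\alpha\to Z_\alpha$. Here $I_\alpha$ is a group scheme over a smooth connected affine scheme $T_\alpha$, and is an extension of a split connected reductive group by a unipotent one. Let $G_{\alpha,\eta}$ be any coherent extension of $\nu_*\eta^{-1}$ to the closure of $Z_\alpha$.

Take $Z_\alpha$ of least dimension with $\cM|_{Z_\alpha}\ne0$. The restriction of $\cM$ to the boundary of $Z_\alpha$ is zero, so $\Gamma(Z,\cM\otimes G_{\alpha,\eta})=\Gamma(BI_\alpha,\nu^*\cM\otimes\eta^{-1})$. A nonzero twisted $\cD$-module on $BI_\alpha$ exists only if the character $\eta$ of the twisting is integral. It descends to the reductive quotient, so its underlying complex is $\eta$ tensored with a complex on $T_\alpha$. The cohomology above thus contains $\Gamma(T_\alpha,\cM|_{T_\alpha})\ne0$ as a summand.
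\end{proof}

\begin{prop}\label{prop:compact}
\begin{enumerate}
\item Let $c$ be irrational or positive, and $V$ tautological. Then $\ind V\in\sD_c(\Bun^d)$ is compact.
\item Let $c$ be arbitrary. For each quasi-compact open $U$ there is a compact $G\in\sD_c(\Bun)$ such that $\Hom(G,\cM)=0$ implies $\cM|_U=0$. For each compact $G$, the functor $\Hom(G,-)$ factors through restriction to some quasi-compact open.
\end{enumerate}
\end{prop}

\begin{proof}
For irrational $c$ both parts follow from the remark after Lemma \ref{lem:van} and from Lemma \ref{lem:detect}. So let $c$ be rational. After shifting by an integer in (2), we have $c>0$.

(1) The $\varpi_R$-weights of $V$ and $V^*$ are bounded independently of the stratum. By Lemma \ref{lem:van} there is a quasi-compact open $U$ with $\Gamma(\Bun^d,\cM\otimes V^*)=\Gamma(U,\cM\otimes V^*)$ for all $\cM$. The right side is continuous in $\cM$.

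(2) We may assume that $U\subset\Bun^d$ is a union of strata. For fixed $c$, Lemma \ref{lem:detect} gives one perfect complex $V$ on $U$ such that $\Gamma(U,\cM\otimes V)=0$ implies $\cM|_U=0$. Extend $V$ to $\Bun^d$ by adding one closed stratum $Y$ at a time.

At each step we can make the weights of $V|_Z$ for $\gamma=\sum_{R<N}\varpi_R$ as negative as we wish, as in \cite{HL}. Indeed, let $V'\to i^!V$ be the part of top weight, and replace $V$ by the cone of $i_*V'\to V$. This lowers the top weight, because $i^!i_*V'$ is filtered by the complexes $V'\otimes\Lambda^q\cN[-q]$.

By Lemma \ref{lem:van} we then have $\Gamma(\Bun^d,\cM\otimes V)=\Gamma(U,\cM\otimes V)$, and we take $G=\ind V^*$. These objects generate $\sD_c(\Bun)$. So every compact object lies in their thick closure, which proves the last assertion.
\end{proof}

\begin{prop}\label{prop:gen}
There is an integer $a_0=a_0(C,N)$ such that the objects $\ind V$, with $V$ tautological, generate $\sD_c(\Bun^d)$ in each of the following cases: \textup{(i)} $c\notin\QQ$; \textup{(ii)} $c\in\QQ$ and $c>N-1$; \textup{(iii)} $c=a/b$ with $a,b\ge a_0$.
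\end{prop}

\begin{proof}
The involution $E\mapsto E^*$ preserves the twisting and takes tautological complexes to shifts of their duals. So we assume that $\Gamma(\Bun^d,\cM\otimes V)=0$ for all tautological $V$, and prove that $\cM=0$. Case (i) follows from Lemma \ref{lem:taut}.

\smallskip\emph{Case} (ii). For $t\gg0$ put $E(t)=E\otimes\omega^{1/2}(tx_0)$ and
\[
\Lambda^-_t=\Lambda^{Nt-d}\bigl(R\Gamma(E(-t))[1]\bigr)\otimes\lambda^{-t},\qquad
\Lambda^+_t=\Lambda^{Nt+d}R\Gamma(E(t))\otimes\lambda^{-t}.
\]
These are retracts of shifted tautological complexes. The $\varpi_R$-weights of $\Lambda_t^\pm$ are at most $(N-R)t\pm d$.

Choose a constant $t_0$ such that $H^0(E(-t))=0$ on $U=\{\widehat\Pi_E(1)\le t-t_0\}$. Then $\Lambda_t^-\simeq\cL^{-1}$ on $U$. For a stratum outside $U$ the first break satisfies $e_R\ge R(t-t_0)$, and we have $cR>N-R$. So for fixed $V$ and $t\gg0$, Lemma \ref{lem:van} gives
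\[
\Gamma(\Bun^d,\cM\otimes V\otimes\cL^{-1})=\Gamma(U,\cM\otimes V\otimes\cL^{-1})=\Gamma(\Bun^d,\cM\otimes V\otimes\Lambda^-_t)=0 .
\]
Thus the $\cD_{c+1}$-module $\cM\otimes\cL^{-1}$ satisfies the same assumption as $\cM$. By induction, so does $\cM\otimes\cL^{-m}$ for all $m\ge0$.

Put $\Xi=\Lambda_t^+\otimes\cL^{-1}$. If the last graded piece of a stratum has slope $<-t$, then $\Xi$ has negative $\varpi_R$-weights at the last break. Let $U'$ be a quasi-compact open union of strata containing all the other strata, as well as the open $U_t=\{H^1(E(t))=0\}$. For $m\gg0$ we get
\[
\Gamma(U',\cM\otimes V\otimes\Xi^{\otimes m})=\Gamma(\Bun^d,\cM\otimes V\otimes\Xi^{\otimes m})=0 .
\]
On $U'$ represent $R\Gamma(E(t))$ by a map of vector bundles $\partial\colon K^0\to K^1$. Contraction with the top exterior power of $\partial^*$ gives a map $\det K^0\otimes(\det K^1)^{-1}\to\Lambda^{Nt+d}K^\bullet$, that is, a map $\cO\to\Xi$. It is an isomorphism on $U_t$ and is zero on the fiber at every other point. So $\colim_m\Xi^{\otimes m}$ is the direct image of $\cO_{U_t}$, and $\Gamma(U_t,\cM\otimes V)=0$. By Lemma \ref{lem:taut}, $\cM$ vanishes on every $U_t$.

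\smallskip\emph{Case} (iii). Here ``bounded'' means bounded in terms of $C$ and $N$. Suppose that $\cM\neq0$. Every stratum with $i^*\cM\ne0$ has all $cd_i\in a\ZZ$. For such strata, consecutive blocks of $\xi_Y$ differ by at least $a/N^2$, and two different vectors $\xi_Y$ are at distance at least $a/N^2$ minus a bounded constant. Choose such a stratum $Y$ with $|\xi_Y|$ minimal. Put $\xi=\xi_Y$ and $\cM_Z=(i^*\cM\otimes\det\cN)|_Z$.

\emph{Step 1: a bounded test object on $Z$.} Up to twisting the $E_i$ by multiples of $x_0$, only finitely many stacks $Z$ occur. Apply Lemma \ref{lem:detect} to each. Write $[L]$ for the character by which $I_\alpha$ acts on a line bundle $L$. By Serre duality, $\omega_{\Bun}\otimes(\det\cN)^2$ differs on $Z$ from $\omega_Z$ by powers of line bundles $\det E_{i,x}$, and $[\det E_{i,x}]=[\lambda_i]$. So the twisting of $\cM_Z$ has the character
\[
\eta=-c\,\eta_0+\tfrac12[\omega_Z]-\sum_i\xi_i[\lambda_i],\qquad \eta_0=\sum_i\Bigl([\cL_i]-\frac{d_i}{N_i}[\lambda_i]\Bigr),
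\]
where $\xi_i\in N_i^{-1}\ZZ$ is the value of $\xi$ on the $i$th block. The rational character $\eta_0$ belongs to a finite list. If $b$ is large, integrality of $\eta$ forces $\eta_0=0$. Hence, up to powers of the $\lambda_i$, only finitely many sheaves $G_{\alpha,\eta}$ are needed.

By Lemma \ref{lem:taut}, each of these lies in the thick closure of finitely many external products of tautological complexes. So there are integers $m_i$, and $n_i$ with bounded sum $n$, such that $\cM_Z\otimes\bigotimes_i(E_i^{\boxtimes n_i}\otimes\lambda_i^{m_i})$ has nonzero direct image to $C^n$. Some geometric fiber of this direct image is nonzero, and we extend the ground field accordingly. Decomposing into irreducible representations of $\prod\GL_{N_i}$, we find highest weights $\beta_x$, indexed by $x_0$ and at most $n$ other points, such that
\begin{equation}\label{eq:nonzero}
\Gamma\Bigl(Z,\cM_Z\otimes\bigotimes_xV_{\beta_x}(\gr E_x)\Bigr)\ne0 .
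\end{equation}
The entries of each $\beta_x$ lie in $[0,n]$, except that a block-constant vector is added to $\beta_{x_0}$. By \eqref{eq:nonzero}, $\beta=\sum\beta_x$ has the same block sums as $\xi$. So $\varepsilon=\beta-\xi$ is bounded and orthogonal to $\xi$.

\emph{Step 2: extension to $\Bun^d$.} Choose an effective divisor $D$ of bounded degree that contains each of our points with multiplicity $\ge n$ and is linearly equivalent to $(\deg D)x_0$. Let $\zeta$ be a fixed block-constant vector with positive, strictly decreasing integer values. Add $\operatorname{mult}_x(D)\zeta$ to $\beta_x$ for each $x\in D$, and subtract $(\deg D)\zeta$ from $\beta_{x_0}$. By linear equivalence this changes neither $\beta$ nor the bundle in \eqref{eq:nonzero}. Now $\beta_x$ is a polynomial dominant weight of $\GL_N$ for $x\ne x_0$. For large $a$ the weight $\beta_{x_0}$ is dominant too, since it lies at bounded distance from $\xi$.

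Let $V=\bigotimes_xV_{\beta_x}(E_x)$, formed with representations of $\GL_N$. It is a retract of a fiber of some $E^{\boxtimes n'}\otimes\lambda^{-k}$ over $C^{n'}$. So $\Gamma(\Bun^d,\cM\otimes V)=0$; base change is valid because this cohomology is computed on a quasi-compact open.

On the other hand, the weights of $V|_Z$ are $\xi$ minus sums of positive roots, and the part of weight $\xi$ is the bundle in \eqref{eq:nonzero}. So \eqref{eq:loccoh} gives $\Gamma_Y(\cM\otimes V)\ne0$. Let $Y'$ be another stratum on which $\cM$ is nonzero, and $\xi'=\xi_{Y'}$. The $\xi'$-weights of $V$ are at most $\langle\beta,\xi'\rangle$. Since $|\xi'|\ge|\xi|$, for large $a$ we have
\[
\langle\beta,\xi'\rangle-|\xi'|^2\le-\tfrac12|\xi'-\xi|^2+\langle\varepsilon,\xi'-\xi\rangle<0 .
\]
So $\Gamma_{Y'}(\cM\otimes V)=0$ by Lemma \ref{lem:van}. Hence $\Gamma(\Bun^d,\cM\otimes V)=\Gamma_Y(\cM\otimes V)\neq0$, a contradiction.
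\end{proof}

\section{The Hitchin fibration and the Fourier--Mukai transform}\label{sec:cl}

\subsection{Higgs bundles}
Let $\cS\to C\times\Aone$ be the bundle of affine lines whose local sections over $C\times\{\sigma\}$ are the $1$-forms with at most a simple pole at $x_0$, of residue $\sigma$. It is a family of surfaces over $\Aone$ with fiber $T^*C$ at $0$. Let $M^d$ be the derived stack of triples $(\sigma,E,\theta)$, where $E\in\Bun^d$ and $\theta\colon E\to E\otimes\omega(x_0)$ has residue $\sigma\cdot\id$. Let $\pi\colon M^d\to\Bun^d$ be the projection. We identify a point of $M^d$ with the spectral sheaf $F$ of $(E\otimes\omega^{(1-N)/2},\theta)$ on $\cS_\sigma$.

By the residue theorem $\sigma=0$ on the classical truncation of $M^d$, which is therefore the usual Higgs stack. The Hitchin base $B$ is a vector space of dimension $N^2(g-1)+1$, and the fibers of the Hitchin map $h$ have dimension $N^2(g-1)$ \cite[\S2]{BD}. The sum is the virtual dimension of $M^d$. So $M^d$ is a classical local complete intersection and $h$ is flat. We keep the parameter $\sigma$ because it gives the right formula for the diagonal in \S\ref{ss:diag}. Fiber products over $\Aone$ are derived.

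If $\Sigma$ is the spectral curve of $F\in M^d$, then $\chi(F)-\chi(\cO_\Sigma)=d$. Let $B^\circ\subset B$ be the locus of integral curves. Products of characteristic polynomials of ranks $N_1$ and $N_2$ have codimension $2N_1N_2(g-1)-1$. So \eqref{eq:ass} gives
\begin{equation}\label{eq:codim}
\operatorname{codim}(B\setminus B^\circ)\ge5 .
\end{equation}

In this section all sheaves are equivariant for the scaling of $(\sigma,\theta)$. Weights of this action are called \emph{grades}; linear functions of $\theta$ have grade $1$. A subscript on a category of sheaves indicates the central weight.

\subsection{The Poincar\'e sheaf}
Fix integers $d,w$. On the open part of $M^d\times_BM^w$ where one of the two sheaves is a line bundle on $\Sigma$, consider the line bundle
\[
\det R\Gamma(F\otimes F')\otimes\det R\Gamma(F)^{-1}\otimes\det R\Gamma(F')^{-1}\otimes\det R\Gamma(\cO_\Sigma).
\]
The complement has codimension $\ge2$. Let $P$ be the non-derived direct image of this line bundle to $M^d\times_BM^w$. It is a coherent sheaf of central weights $(w,d)$, symmetric in the two factors. Arinkin's theorem says that over $B^\circ$ the kernel $P$ gives an equivalence from sheaves of central weight $-d$ on $M^w$ to sheaves of central weight $w$ on $M^d$; see \cite{Ar}, and \cite[\S4]{MSY} for the twisted form.

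Let $n=w+Nk\ge0$. Let $\Hilb_n$ be the relative Hilbert scheme of $n$ points of $\cS/\Aone$, and $\cS^n$ the fiber power over $\Aone$. The isospectral Hilbert scheme has projections $\psi$ to $\Hilb_n$ and $\rho$ to $\cS^n$. By \cite{Ha,BKR}, $\psi$ is finite and flat, and $\rho_*\psi^*$ is an equivalence $\QCoh(\Hilb_n)\simeq\QCoh(\cS^n/S_n)$.

Let $\cZ_n$ be the scheme of pairs $\Sigma\supset\Delta$, with $\Sigma\in B$ and $\Delta$ of length $n$. Punctual Hilbert schemes of length $l$ have dimension $l-1$. So the subschemes of length $n$ supported set-theoretically on a given curve form a family of dimension $n$. As $\cZ_n$ is cut out of $\Hilb^n(T^*C)\times B$ by $n$ equations, it is a local complete intersection, flat over $B$. Define
\[
q_n\colon\cZ_n\to\Hilb_n,\quad(\Sigma,\Delta)\mapsto\Delta,\qquad
\alpha_n\colon\cZ_n\to M^w,\quad(\Sigma,\Delta)\mapsto I_\Delta^\vee(-kx_0),
\]
where $I_\Delta^\vee$ is the dual on $\Sigma$ of the ideal of $\Delta$.

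The fiber of $\alpha_n$ over $F'$ is the space of injections $\cO_\Sigma\to F'(kx_0)$ with finite cokernel. So $\alpha_n$ lands in the open substack $M^w_{\mathrm{reg}}$ of sheaves that are generically line bundles on $\Sigma$, and it is smooth where $H^1(F'(kx_0))=0$. Every point of $M^w_{\mathrm{reg}}$ is in the image of this smooth locus for large $k$. The map $I_\Delta\mapsto I_\Delta(-x_0)$ is a regular embedding $\cZ_n\to\cZ_{n+N}$ of codimension $N$ over $M^w$.

\begin{prop}[cf.\ \cite{Ar,Li,Fan}]\label{prop:P}
The sheaf $P$ is maximal Cohen--Macaulay on $M^d\times_BM^w_{\mathrm{reg}}$. Up to a shift of grade, on $M^d\times_\Aone\Hilb_n$ we have
\[
(1\times q_n)_*(1\times\alpha_n)^*P\simeq Q_n:=(\psi_*\rho^*F^{\boxtimes n})^{\mathrm{sign}}\otimes(\det\cO_\Delta)^{-1}\otimes\lambda^{-k}.
\]
\end{prop}

\begin{proof}
Locally $F^{\boxtimes n}$ has a free resolution of length $n$. By the dimension count above, its pullback by $\rho$ is supported in codimension $n$ in every fiber over $M^d$. So $Q_n$ is a Cohen--Macaulay sheaf of codimension $n$, and its associated points lie over the generic point of $B$.

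Where $\Delta$ is supported in the smooth locus of $\Sigma$, the sheaf $Q_n$ is the line bundle $\operatorname{Norm}_\Delta(F)\otimes\lambda^{-k}$ on $M^d\times_B\cZ_n$ \cite[\S4]{Ar}, and this is the pullback of $P$. Hence $Q_n$ is a maximal Cohen--Macaulay sheaf on $M^d\times_B\cZ_n$, and it agrees with the pullback of $P$ outside codimension $2$.

Where $\alpha_n$ is smooth, flat base change now identifies the pullback of $P$ with $Q_n$. This proves the first assertion. In general $\alpha_n$ is a regular embedding followed by a smooth map. So the derived pullback of $P$ is a maximal Cohen--Macaulay sheaf, and it equals $Q_n$.
\end{proof}

\subsection{Varying the number of points}
Let $\cH_n\subset\Hilb_n$ be the open set where the functions of degree $<N$ along the fibers of $\cS\to C\times\Aone$ surject onto $\cO_\Delta$. It contains the image of $q_n$.

Let $z$ be a coordinate at $x_0$. For an ideal $I\in\cH_n$, choose near $x_0$ an element $f\in I$ that is monic of degree $N$, and put $I'=zI+(f)$. If $I_{<N}$ is the part of $I$ of degree $<N$, then $I=I_{<N}\oplus(f)$ and $I'=zI_{<N}\oplus(f)$. So $I'\in\cH_{n+N}$ and $I=(I':z)$, and the possible $I'$ form a torsor under $I_{<N}/zI_{<N}$. We obtain
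\[
\cH_n\xleftarrow{\ u\ }\cH_n^+\xrightarrow{\ v\ }\cH_{n+N}.
\]
Here $u$ is an affine bundle of rank $N$. The map $v$ is a closed embedding of codimension $N$, onto the locus where $\cO_\Delta/z$ has length $N$. The preimage of $\cH_n^+$ in $\cZ_{n+N}$ is $\cZ_n$. It has the expected codimension, so this Cartesian square is Tor-independent. By base change,
\[
\alpha_{n+N*}\,q_{n+N}^*\circ v_*u^*\simeq\alpha_{n*}q_n^* .
\]

Let $\sK$ be the colimit of the categories $\Perf(\cH_n)$, $n\equiv w\bmod N$, along the functors $v_*u^*$. Let $U_m$ be the quasi-compact open substack of a component of $\Bun$ where all quotient bundles have slope $\ge-m$, and put $M_m=\pi^{-1}(U_m)$. Let $\sQ^w_e\subset\QCoh(M^w)_e$ be the full subcategory of direct images from the various $M^w_m$. Taking the part of central weight $-d$ of $\alpha_{n*}q_n^*$, we get a functor $p$, and $P$ gives a functor $\Phi_0$:
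\[
\sK\xrightarrow{\ p\ }\sQ^w_{-d}\xrightarrow{\ \Phi_0\ }\QCoh(M^d)_w,\qquad \ell:=\Phi_0\circ p .
\]
Let $\sP=\sP^w_{-d}$ and $\sT=\sT^d_w$ be the thick closures of the images of $p$ and $\ell$.

By Proposition \ref{prop:P}, the restriction $\ell_n$ of $\ell$ to $\Perf(\cH_n)$ has kernel $Q_n$. Compose it with the localization $\QCoh(\cS^n/S_n)\simeq\QCoh(\Hilb_n)\to\QCoh(\cH_n)$, where the equivalence is twisted by $\det\cO_\Delta$ and the sign character. The kernel becomes $F^{\boxtimes n}\otimes\lambda^{-k}$. The category $\QCoh(\cS^n/S_n)$ is generated by objects induced from external products of line bundles on $C$. So $\sT$ is the thick closure of the complexes $\pi^*V$ and their shifts of grade, with $V$ tautological of central weight $w$.

\begin{lem}\label{lem:twist}
Tensoring by $\cL$ is an equivalence $\sP^w_e\simeq\sP^w_{e+w}$.
\end{lem}

\begin{proof}
We have $\omega_\Sigma=\omega^N|_\Sigma$, so $I_\Delta^\vee/\cO_\Sigma$ is the linear dual of $\cO_\Delta\otimes\omega^N$. Hence $\alpha_n^*\cL$ is, up to a shift of grade, the pullback by $q_n$ of the line bundle $\det\Gamma(\cO_\Delta\otimes\omega^{N/2}(kx_0))^{-1}$. Apply the projection formula.
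\end{proof}

\subsection{Resolution of the diagonal}\label{ss:diag}

\begin{lem}\label{lem:diag}
Let $m\le m'$ and $s\ge0$, and let $G$ be a perfect complex on $U_m\times U_{m'}$. Consider points $(E_1,E_2)$ with $E_2=E'\oplus E''$, where all quotient bundles of $E'$ have slope $\ge-m$. Let $t\in\Gm$ act on $E''$ by $t^{-1}$, and suppose that the weights of $G$ at all such points are $\le s$. Then for $k>s+N^2(g-1)$ restriction to the diagonal is an isomorphism
\[
\Gamma(\fX|_{U_m\times U_{m'}},G\otimes\delta^k)\simeq\Gamma(U_m,G|_{U_m}).
\]
\end{lem}

\begin{proof}
Take an effective divisor $D$ of large degree. The stack $\fX'$ of maps $\varphi\colon E_1(-D)\to E_2$ is a vector bundle over $U_m\times U_{m'}$. Inside it, $\fX$ is the derived zero locus of a section of $W=\Ext^1(E_1|_D,E_2)$. We must show that $\cO_\fX\otimes G\otimes\delta^k$ has no cohomology with support in the locus where $\varphi$ is not injective.

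Stratify this locus by the rank $r\ge1$ and the degree of $E''=E_2/E'$, where $E'$ is the saturation of the image of $\varphi$. A stratum is the stack $Y$ of data $(E_1,\,E'\subset E_2,\,\varphi\colon E_1(-D)\to E')$ with $\varphi$ generically surjective. Indeed, $Y\to\fX'$ is injective and is proper away from the deeper strata. It is unramified because $\Hom(E',E'')$ injects into $\Hom(E_1(-D),E'')$.

On $\fX$ all quotient bundles of $E'$ have slope $\ge-m$, so we may replace $Y$ by the open part where this holds. Then $Y$ is smooth. It is the stack of all extensions of $E''$ by $E'$ over the stack $Z$ of data $(E_1,E',\varphi,E'')$.

We apply \S\ref{ss:weights} with the given action on $E''$. The weights of $\gr_*\cO_Y$ are $\le0$. The normal bundle has weight $-1$ and rank
\[
\chi(E_1(-D),E'')-\chi(E',E'')=rN\deg D-r^2(g-1),
\]
since $E_1$ and $E_2$ have the same degree. The terms $\Lambda^qW^*$ of the Koszul complex have weights $\le rN\deg D$, and $\delta$ has weight $-r$. So all weights of $\Lambda^qW^*\otimes G\otimes\delta^k\otimes\det\cN$ are at most $s-kr+r^2(g-1)<0$.
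\end{proof}

\begin{prop}\label{prop:loc}
\begin{enumerate}
\item For each $m$, the functor $\Ind\sK\to\QCoh(M^d_m)_w$ induced by $\ell$ is a localization.
\item The functor $\Ind\sK\to\Ind\sT$ is a localization.
\item The counit of $\Ind\sK\to\QCoh(M^d)_w$ is an isomorphism on $\pi^*(W\otimes\cL^{-1})$, for $W$ tautological of central weight $w+d$.
\end{enumerate}
\end{prop}

\begin{proof}
In each case $\ell\ell^R=\colim_n\ell_n\ell_n^R$, compatibly with the counits. We compute $\ell_n\ell_n^R$ on $\cS^n/S_n$. By Serre duality on the fibers of $\cS\to\Aone$, its kernel on $M^d\times_\Aone M^d$ is
\[
\Sym^n\bigl(\RHom_{\cS/\Aone}(F_1,F_2)^*\bigr)\otimes\delta^k ,
\]
where $F_2$ is the variable of integration. These are the functions of degree $n$ on the derived stack of maps $\varphi\colon F_1\to F_2$, twisted by $\delta^k$. The counit restricts such a function to the open substack of isomorphisms, which is the diagonal, and divides it by $\det\varphi(x_0)^k$.

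The stack of maps $F_1\to F_2$ is the relative spectrum over $\fX$ of $\Sym\mathcal C$. Here $\mathcal C$ has grade $1$ and is an iterated extension of $\cO$, the tangent complexes of the two copies of $\Bun^d$, and $\RHom(E_1,E_2\otimes\omega)^*[1]$. So for perfect complexes $V_1,V_2$ of central weight $w$, the part of grade $j$ of $\Hom(\pi^*V_1,\ell_n\ell_n^R\pi^*V_2)$ is
\begin{equation}\label{eq:comonad}
\Gamma\bigl(\fX,(V_1^*\boxtimes V_2)\otimes\Sym^j\mathcal C\otimes\delta^k\bigr).
\end{equation}
The central weights select the degree $n$ automatically. This computation is also valid over the whole of $\Bun^d$ for the complexes in (2) and (3). Indeed, in a fixed grade all complexes involved have bounded amplitude, and the codimension of $\Bun^d\setminus U_m$ tends to infinity. So in each range of cohomological degrees everything is computed on some $U_m$.

It remains to show that, for fixed $j$ and large $k$, restriction of \eqref{eq:comonad} to the diagonal is an isomorphism. We apply Lemma \ref{lem:diag} to the graded pieces of $(V_1^*\boxtimes V_2)\otimes\Sym^j\mathcal C$. The weights of $\Sym^j\mathcal C$ are at most $j$.

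For (1), take $m'=m$ and any perfect $V_1,V_2$ on $U_m$. For (2), take $V_1,V_2$ tautological. Then $s$ does not depend on $m=m'$, and we pass to the limit. For (3), take $V_1$ perfect on $U_m$ and $V_2=W\otimes\cL^{-1}$. The weight of $\cL^{-1}$ is $\deg E''\le d+N|m|$. So $s$ does not depend on $m'$, and we let $m'\to\infty$.
\end{proof}

\subsection{The classical equivalence}

\begin{lem}\label{lem:formal}
Let $\sK$ and $\sK'$ be small categories, and let $\sA$ and $\sB$ be stable and idempotent complete. Suppose given exact functors
\[
\sK\xrightarrow{\ p\ }\sB\xrightarrow{\ \Phi\ }\sA\xrightarrow{\ \coeff\ }\Fun(\sK',\Vect)
\]
such that $\Upsilon=\coeff\circ\Phi$ is fully faithful. Let $\sB_0$ and $\sA_0$ be the thick closures of the images of $p$ and $\Phi p$. Then there is a functor $\Psi\colon\sA_0\to\sB_0$ with $\Upsilon\Psi\simeq\coeff$ and $\Psi\Phi\simeq\id_{\sB_0}$. If $\Ind\sK\to\Ind\sA_0$ is a localization, then $\Phi\colon\sB_0\to\sA_0$ is an equivalence.
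\end{lem}

\begin{proof}
The functor $\coeff$ takes $\sA_0$ into the thick subcategory $\Upsilon(\sB_0)$. Put $\Psi=\Upsilon^{-1}\circ\coeff$. Then $\Psi\Phi\simeq\id$, and so $\Phi\Psi\circ\Phi p\simeq\Phi p$. Precomposition with a localization is fully faithful, so under the last assumption $\Phi\Psi\simeq\id$.
\end{proof}

\begin{thm}\label{thm:classical}
The functor $\Phi_0\colon\sP\to\sT$ is an equivalence.
\end{thm}

\begin{proof}
Let $\sK',p',\ell'$ be defined with $d$ and $w$ interchanged. Write $\langle G,G'\rangle$ for the part of grade $0$ of $\Gamma(G\otimes G')$, and put $\coeff(G)=\langle G,p'(-)\rangle$. By the symmetry of $P$, for $X\in\sQ^w_{-d}$ we have $\coeff(\Phi_0X)=\langle X,\ell'(-)\rangle$. On $\QCoh(M^w_m)_{-d}$ this functor is dual to the localization of Proposition \ref{prop:loc}(1), so it is fully faithful. Now apply Lemma \ref{lem:formal} and Proposition \ref{prop:loc}(2).
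\end{proof}

\section{Quantization of the Poincar\'e sheaf}\label{sec:quant}

\subsection{Removing the center}\label{ss:flat}
Let $\Bun^{\flat}\to\Bun$ be the $\Gm$-torsor of trivializations of $\lambda$. Sheaves of central weight $w$ on $\Bun$ are the same as sheaves on $\Bun^\flat$ on which $\mu_N$ acts by the character $w$. The pullback of $M$ to $\Bun^\flat$ is $T^*\Bun^\flat$. In particular this cotangent stack is classical, and all of Section \ref{sec:cl} can be read on it. From now on $M$ denotes $T^*\Bun^\flat$.

For $w=-cd\in\ZZ$, let $\sD^{\flat}_c(\Bun^d)$ be the category of $\cD_c$-modules on $\Bun^{\flat,d}$ with $\mu_N$-character $w$. Tensoring a bundle by a line gives a $\mu_N$-gerbe $\Bun^{\flat,d}\times B\Gm\to\Bun^d$. The twisting pulls back to a product, whose factor on $B\Gm$ is integral. Hence
\begin{equation}\label{eq:center}
\sD_c(\Bun^d)\simeq\sD^\flat_c(\Bun^d)\otimes\sD(B\Gm).
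\end{equation}
Tensoring with the constant sheaf on $B\Gm$ does not change the underlying $\cO$-module. So Propositions \ref{prop:compact} and \ref{prop:gen} hold for $\sD^\flat_c$ as well.

Let $\cD_{c,\hbar}$ be the Rees algebra of $\cD_c$ on $\Bun^\flat$, with $\hbar$ of grade $1$. On a quotient stack $Y/G$, a module over it is an equivariant graded module over the Rees algebra on $Y$, on which the quantum moment map acts as $\hbar$ times the derivative of the $G$-action. Setting $\hbar=0$ gives a graded sheaf on $M$, and setting $\hbar=1$ gives a $\cD_c$-module.

\begin{thm}\label{thm:quant}
Let $c\ne0$ and $w=-cd$. There is a coherent graded module $\cK_\hbar$ over $\cD_{c,\hbar}\boxtimes\cD_{1/c,\,c\hbar}$ on $\Bun^{\flat,d}\times\Bun^{\flat,w}$, without $\hbar$-torsion, such that $\cK_\hbar/\hbar\simeq P$ on $(M^d\times M^w_{\mathrm{reg}})\cup(M^d_{\mathrm{reg}}\times M^w)$.
\end{thm}

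The rescaling of $\hbar$ by $c$ in the second factor corresponds to the rescaling of the Hitchin base in \cite{Tr}. The rest of this section proves the theorem.

\subsection{The obstruction group}
Let $M^\circ=h^{-1}(B^\circ)$. It is a $\mu_N$-gerbe over a smooth symplectic variety. On $M^{d,\circ}\times M^{w,\circ}$ the algebra of Theorem \ref{thm:quant} microlocalizes to a sheaf of algebras $\cA$. It quantizes the sum of the first Poisson bivector and $c$ times the second. Suppose that $P$ has been lifted to a graded $\cA/\hbar^m$-module, flat over $\CC[\hbar]/\hbar^m$. The obstruction to the next lift is a class $o_m\in\Ext^2(P,P)$ of grade $-m$.

Let $f$ be a linear function on $B$, and let $\bar f$ be the difference of its pullbacks to the two factors. It vanishes on $X=M^d\times_BM^w$. For a complex $G$ on $X$, multiplication by $\bar f$ on $R\mathcal Hom_{M\times M}(G,G)$ has two null-homotopies, one from each argument. Their difference is an operator $\iota_f$ of degree $-1$. It commutes with $B$-linear Fourier--Mukai transforms in either factor. If $G$ is a line bundle on a smooth substack with normal bundle $\cN$, then $\iota_f$ acts on $\mathcal Ext^q(G,G)=\Lambda^q\cN$ by contraction with $d\bar f$.

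\begin{lem}\label{lem:obs}
Let $o\in\Ext^2(P,P)$ be a class of grade $-m$ on $M^{d,\circ}\times M^{w,\circ}$. Then $o=0$ in each of the following cases:
\begin{enumerate}
\item $m=1$ and all $\iota_fo$ vanish over a dense open subset of $B$;
\item $m=2$ and all $\iota_f\iota_{f'}o$ vanish over a dense open subset of $B$;
\item $m\ge3$.
\end{enumerate}
\end{lem}

\begin{proof}
By Arinkin's theorem we may replace $P$ by the kernel of the identity functor. Then $\Ext^2$ is filtered by subquotients of the groups $H^p(M^\circ,\Lambda^qT)$ with $p+q=2$. The symplectic form identifies grade $j$ of this group with grade $j+q$ of $H^p(M^\circ,\Omega^q)$.

The stack $M$ is Cohen--Macaulay and its cotangent complex $L_M$ has amplitude $[-1,1]$. So \eqref{eq:codim} gives $H^p(M^\circ,\Omega^q)=H^p(M,\Lambda^qL_M)$ for $p+q=2$. This group has no negative grades, and its part of grade $0$ is the Hodge cohomology $H^p(\Bun^{\flat,d},\Lambda^qL)$. This proves (3), and shows that $H^2(\cO)$ never contributes.

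By \cite{AB} and Hodge--de Rham degeneration \cite[\S\S7--9]{Te}, every $2$-form on $\Bun^{\flat,d}$ comes from the Jacobian of $C$. The group $H^1(\Bun^{\flat,d},L)$ is spanned by $c_1(\cL)$ and $H^{1,1}$ of that Jacobian. Let $J$ be a smooth Hitchin fiber, a torsor under $\Pic^0(\Sigma)$. The norm map from $J$ to the Jacobian of $C$ is surjective with positive-dimensional fibers, and $\cL^{-1}|_J$ is ample. So both groups inject into the Hodge cohomology of $J$.

In case (2), $o$ is determined by its bivector, which corresponds to a $2$-form of grade $0$. The Hamiltonian fields of the functions $f$ span the tangent bundle of $J$. So the assumption says that this form vanishes on $J$, and $o=0$.

In case (1), the bivector of $o$ corresponds to a $2$-form of grade $1$ that is killed by vertical vectors. It is thus the pullback of a $2$-form on a dense open subset of $B$. That form is regular on $B$, because $h$ has smooth points in every fiber over $B^\circ$. Regular $2$-forms on $B$ have grade $\ge2$, so the bivector is zero. Now $o$ is determined by a class in $H^1(T)$, which corresponds to a class of grade $0$ in $H^1(\Omega^1)$. The assumption says that its restriction to $J$ is killed by contraction with all invariant vector fields. So the restriction is zero, and $o=0$.
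\end{proof}

\subsection{Vanishing of the obstructions}

\begin{prop}\label{prop:formal}
Over $B^\circ$ there is a compatible system of graded $\cA/\hbar^m$-modules $\cK_m$, flat over $\CC[\hbar]/\hbar^m$, with $\cK_1=P$.
\end{prop}

\begin{proof}
We check conditions (1) and (2) of Lemma \ref{lem:obs}. Restrict to a small affine open set of smooth spectral curves. There $X$ is smooth and is cut out by the Poisson-commuting functions $\bar f$, and $P$ is a line bundle on it. The Hamiltonian field $\tau_f$ of $\bar f$ is tangent to the fibers $J\times J'$ of $X\to B$. On such a fiber it is the invariant field $(u,-cu)$, where $u\in H^1(\cO_\Sigma)$ is the Hamiltonian field of $f$.

\emph{A flat partial connection.} Consider the twisting $P\otimes(\cL^c\boxtimes\cL^{1/c})$ on $J\times J'$. Give the three line bundles metrics with invariant curvature, and let $H$ be the Hermitian form of $\cL|_J$. By the formula for $P$, the curvature of the resulting Chern connection is the $(1,1)$-form with sesquilinear form
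\[
cH(u,u')+H(u,v')+H(v,u')+c^{-1}H(v,v')=H(cu+v,u')+c^{-1}H(cu+v,v').
\]
Its contraction with every $\tau_f$ is zero. So the Chern connection gives commuting holomorphic lifts of the $\tau_f$ to the Atiyah algebroid of the twisting. Any other holomorphic lifts differ from these by constants, so they commute too.

The locus where one of the two underlying bundles is not stable has codimension $\ge2$ in a general $J\times J'$ \cite[Theorem II.6]{Fal}. Removing it does not change $H^0(\cO)$ and is injective on $H^1(\cO)$. So we may compute over the stable locus, where $\Bun^\flat$ is Deligne--Mumford.

\emph{First order.} Trivialize $\cL$ locally on both factors. Then $\cA$ becomes the algebra of operators on half-densities. The formal adjoint, with $\hbar\mapsto-\hbar$, is an anti-involution which is the identity modulo $\hbar$. So $\bar f$ has local self-adjoint lifts $\hat f$, unique modulo $\hbar^2$. The element $\hbar^{-1}[\hat f,\hat f']$ is a self-adjoint lift of $0$, and therefore
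\begin{equation}\label{eq:comm}
[\hat f,\hat f']\equiv0\pmod{\hbar^3}.
\end{equation}

First-order deformations of $P$ exist locally. On each of them $\nabla_f=\hbar^{-1}\hat f$ defines an operator on $P$ with symbol $\tau_f$. This identifies the local isomorphism classes of deformations with the families $(\nabla_f)$, as both are torsors under the normal bundle of $X$; compare \cite{BGP}. Changing the trivializations by units $u_1,u_2$ changes $\nabla_f$ by the derivative of $c\log u_1+c^{-1}\log u_2$ along $\tau_f$. Since our modules are twisted by $\cL^{-c}\boxtimes\cL^{-1/c}$, the $\nabla_f$ are intrinsically lifts of the $\tau_f$ to the Atiyah algebroid of $P\otimes(\cL^c\boxtimes\cL^{1/c})$.

Thus $o_1$ vanishes locally, and $\iota_fo_1\in H^1(X,\cO)$ is, up to sign, the class of the torsor of lifts of $\tau_f$. It vanishes on every general fiber $J\times J'$. The first direct image of $\cO_X$ to $B$ is locally free on our open set, so $\iota_fo_1=0$ there. By Lemma \ref{lem:obs}, $o_1=0$.

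\emph{Second order.} Choose any graded first-order deformation $\cK_2$ over $B^\circ$. Its operators $\nabla_f$ commute, by the discussion above. Locally $\cK_2$ is the quotient of $\cA/\hbar^2$ by the left ideal generated by elements $\hat f-\hbar\phi_f$, where $f$ runs through a basis. By \eqref{eq:comm},
\[
[\hat f-\hbar\phi_f,\ \hat f'-\hbar\phi_{f'}]\equiv-\hbar^2(\tau_f\phi_{f'}-\tau_{f'}\phi_f)\pmod{\hbar^3},
\]
and the function in parentheses vanishes on $X$. So the Koszul relations among the $\bar f$ lift modulo $\hbar^3$, and the same generators define a flat lift of $\cK_2$ locally. Hence the image of $o_2$ in $\mathcal Ext^2(P,P)$ vanishes generically, and so do all $\iota_f\iota_{f'}o_2$. By Lemma \ref{lem:obs}, $o_2=0$, and all later obstructions vanish as well.
\end{proof}

\subsection{Extension to the whole stack}

\begin{proof}[Proof of Theorem \ref{thm:quant}]
Work on an affine open subset $Y$ of a quotient presentation of a quasi-compact part of $\Bun^{\flat,d}\times\Bun^{\flat,w}$. We regard $X$ as a closed subscheme of $T^*Y$. Let $\Omega\subset T^*Y$ be the complement of the part of $X$ over $B\setminus B^\circ$. The $\cK_m$ give sheaves on $\Omega$. Let $X_{\mathrm{bad}}\subset X$ be the closed set where neither sheaf lies in $M_{\mathrm{reg}}$.

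By \eqref{eq:codim} we have $H^0(\Omega,P)=H^0(T^*Y,P)$. The module $H^1(\Omega,P)$ is the second local cohomology of $P$ along a subset of codimension $\ge5$ in $X$, outside which $P$ is maximal Cohen--Macaulay. It is finitely generated by Grothendieck's finiteness theorem \cite[VIII.2.3]{SGA}. By Proposition \ref{prop:P} and symmetry it is supported on $X_{\mathrm{bad}}$.

In particular, the grades of $H^i(\Omega,P)$ are bounded below for $i=0,1$. So in each grade the system $H^0(\Omega,\cK_m)$ stabilizes. Let $K^i$ be the cohomology of the derived limit of $\Gamma(\Omega,\cK_m)$, taken grade by grade. The modules $K^0$ and $K^1$ have grades bounded below, $K^0$ has no $\hbar$-torsion, and
\[
0\to K^0/\hbar\to H^0(\Omega,P)\to\ker(\hbar|K^1)\to0,\qquad K^1/\hbar\subset H^1(\Omega,P).
\]
By the graded Nakayama lemma, $K^0$ and $K^1$ are finitely generated.

Let $K_{\mathrm{tors}}$ be the $\hbar$-power torsion in $K^1$. It is killed by a power of $\hbar$, and $K_{\mathrm{tors}}/\hbar$ embeds in $K^1/\hbar$. So $\ker(\hbar|K^1)$ is supported on $X_{\mathrm{bad}}$, and $K^0/\hbar=P$ outside $X_{\mathrm{bad}}$.

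In each grade $K^0$ is the non-derived direct image of a single $\cK_m$. So its formation commutes with smooth base change, and it inherits the equivariant structure. The modules $K^0$ therefore glue to the required $\cK_\hbar$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

\subsection{Outline of the argument}
Fix $c\ne0$ and integers $d$ and $w=-cd$. Put
\[
\sA=\sD^\flat_c(\Bun^d),\qquad\sA'=\sD^\flat_{1/c}(\Bun^w).
\]
Both are compactly generated, hence dualizable, so tensoring with them commutes with limits of categories. Thus the specialization of $\cK_\hbar$ at $\hbar=1$ is an object of $\sA\otimes\sA'$. It defines mutually dual functors
\[
\Phi\colon\sA'^\vee\to\sA,\qquad\Phi'\colon\sA^\vee\to\sA' .
\]
The situation is symmetric under $(c,d,w)\mapsto(1/c,w,d)$, and primes will refer to this symmetry.

In \S\ref{ss:qobj} we quantize Theorem \ref{thm:classical} and Proposition \ref{prop:loc}. In \S\ref{ss:inv} we prove that $\Phi$ is an equivalence, first when Proposition \ref{prop:gen} applies to both $c$ and $1/c$, and then when $c$ is large. In \S\ref{ss:mod} we pass to all levels.

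\subsection{Quantization of the classical equivalence}\label{ss:qobj}
Call a graded module $X$ \emph{complete} if $X\simeq\lim X/\hbar^m$ in the graded category. This holds if locally each cohomology group has grades bounded below. A complete module with zero reduction modulo $\hbar$ is zero.

Let $\sT_\hbar$ be the category of complete left $\cD_{c,\hbar}$-modules on $\Bun^{\flat,d}$ whose reduction lies in $\sT$. It is the thick closure of the induced modules $\ind_\hbar V$, with $V$ tautological, and their shifts of grade. To see this, restrict the reduction of $X\in\sT_\hbar$ to the zero section. The result is a finite sum of complexes $V_j$ of grade $j$, each in the thick closure of the tautological ones. For the least $j$ that occurs, $V_j$ is the lowest graded piece of $X$. Passing to the cone of $\ind_\hbar V_j\to X$ removes $V_j$, and we conclude by induction.

Let $\sP_\hbar$ be the category of complete right $\cD_{1/c,c\hbar}$-modules on $\Bun^{\flat,w}$ that are direct images from some $U_m$ and whose reduction lies in $\sP$. Let $\Phi_\hbar$ be the functor of pairing with $\cK_\hbar$.

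\begin{prop}\label{prop:PT}
The functor $\Phi_\hbar$ is an equivalence $\sP_\hbar\to\sT_\hbar$.
\end{prop}

\begin{proof}
Let $X\in\sP_\hbar$ be a direct image from $U_m$, and let $V$ be a vector bundle on $U_m$. The scheme $\cZ_n$ is proper over $\Sym^n(T^*C)\times B$. The latter is affine over $\Sym^nC$, with an algebra of functions of non-negative grades. So the cohomology of any graded coherent sheaf on $\cZ_n$ has grades bounded below. It follows that $\Gamma(U_m,(X/\hbar)\otimes V)$ has grades bounded below, and lies in a finite range of cohomological degrees independent of $V$. By completeness the same holds for $\Gamma(U_m,X\otimes V)$.

Over an affine chart of the first factor, resolve the coherent module $\cK_\hbar$ by modules induced from graded vector bundles on $U_m$. We find that each cohomology group of $\Phi_\hbar X$ has grades bounded below. So $\Phi_\hbar X$ is complete. Its reduction is $\Phi_0(X/\hbar)$ by Theorem \ref{thm:quant}, because objects of $\sP$ are direct images from $M^w_{\mathrm{reg}}$.

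Hence $\Phi_\hbar$ maps $\sP_\hbar$ to $\sT_\hbar$. The graded mapping complexes in both categories are complete, and modulo $\hbar$ they are those of $\sP$ and $\sT$. So $\Phi_\hbar$ is fully faithful by Theorem \ref{thm:classical}.

Let $V$ be tautological and $X_0=\Phi_0^{-1}(\pi^*V)$. Then $\Ext^*(X_0,X_0)=\Ext^*(\pi^*V,\pi^*V)$ has no negative grades. View $X_0$ as a module over the category of pullbacks of vector bundles on a suitable $U_m$. The obstructions to lifting this module structure to $X_0[[\hbar]]$, order by order, lie in negative grades of $\Ext^2(X_0,X_0)$. So $X_0$ lifts to some $X\in\sP_\hbar$. The lowest graded piece of $\Phi_\hbar X$ is $V$. The resulting map $\ind_\hbar V\to\Phi_\hbar X$ is an isomorphism modulo $\hbar$, hence an isomorphism. Since $\sP_\hbar$ is stable and idempotent complete, $\Phi_\hbar$ is essentially surjective.
\end{proof}

Setting $\hbar=1$ is a colimit over grades, and it need not commute with cohomology of the non-quasi-compact stack $\Bun$. So Proposition \ref{prop:PT} does not by itself compare any mapping complexes in $\sA'^\vee$ and $\sA$. We use it only to define functors.

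Let $\sB\subset\sA'^\vee$ be the union of the full subcategories $\sD^\flat_{1/c}(U_m)^\vee$. Setting $\hbar=1$ in $\sT_\hbar$ and in $\sP_\hbar\simeq\sT_\hbar$ gives
\begin{equation}\label{eq:lp}
\ell_1\colon\sT_\hbar\to\sA,\qquad p_1\colon\sT_\hbar\to\sB,\qquad\Phi\circ p_1\simeq\ell_1 .
\end{equation}

\begin{prop}\label{prop:qloc}
\begin{enumerate}
\item For each $m$, the functor $\Ind\sT_\hbar\to\sD_c^\flat(U_m)$ induced by $\ell_1$ is a localization.
\item If $c$ is rational and $c>N$, then $\ell_1\colon\Ind\sT_\hbar\to\sA$ is a localization.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Setting $\hbar=1$ is a localization. So it suffices to treat the functor from $\Ind\sT_\hbar$ to graded $\cD_{c,\hbar}$-modules on $U_m$. This functor preserves compact objects. Evaluate its counit on $\ind_\hbar V_2$ and apply $\Hom(\ind_\hbar V_1,-)$, with $V_1,V_2$ perfect on $U_m$. Mapping complexes between induced modules have grades $\ge0$. So the target has grades $\ge0$, and so does the source, which is a bar complex built from such mapping complexes. We may therefore check the counit modulo $\hbar$. There it is the counit of $\Ind\sT\to\QCoh(M^d_m)_w$, which is a localization by Proposition \ref{prop:loc}(1),(2).

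(2) The functor preserves compact objects by Proposition \ref{prop:compact}. By Proposition \ref{prop:gen}(ii) for the level $c-1$, the objects $\cM=\ind(W\otimes\cL^{-1})$ with $W$ tautological generate $\sA$. We check the counit on them. Let $\cM_\hbar=\ind_\hbar(W\otimes\cL^{-1})$ and $\widetilde\cM=\Hom(-,\cM_\hbar)\in\Ind\sT_\hbar$. The argument of (1), with Proposition \ref{prop:loc}(2),(3), gives $\ell_1\widetilde\cM\simeq\cM$. As $\ell_1$ inverts $\hbar$, it remains to prove that $\ell_1^R\cM=\widetilde\cM[\hbar^{-1}]$. This means that for tautological $V$ the functor $\Gamma(\Bun^d,V^*\otimes-)$ commutes with the colimit over the order filtration of $\cM$.

The graded pieces of $V^*\otimes\cM$ are $V^*\otimes W\otimes\cL^{-1}\otimes\Sym^jT$, where $T$ is the tangent complex of $\Bun^\flat$. At a break $R$ of a stratum, the part of $T$ of positive $\varpi_R$-weight is $\Hom(E/E_{(R)},E_{(R)})[1]$. It is odd, of rank $r'$. So the weights of $\Sym^jT$ are at most $r'$ for every $j$. By \eqref{eq:rr}, the weights of these graded pieces tensored with $\det\cN$ are at most a constant minus $e_R$. By \S\ref{ss:weights}, one quasi-compact open computes the cohomology of every step of the filtration. By Lemma \ref{lem:van} it can be chosen to compute that of $V^*\otimes\cM$ too. On this open, cohomology commutes with colimits.
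\end{proof}

\subsection{Invertibility of the kernel}\label{ss:inv}
Define continuous functors to $\Fun(\sT'_\hbar,\Vect)$ by
\[
\coeff(\cM)=\langle p_1'(-),\cM\rangle\quad(\cM\in\sA),\qquad\Upsilon(X)=\langle X,\ell_1'(-)\rangle\quad(X\in\sA'^\vee).
\]
The relation $\Phi'p_1'\simeq\ell_1'$ gives $\coeff\circ\Phi\simeq\Upsilon$. By Proposition \ref{prop:qloc}(1), $\Upsilon$ is fully faithful on $\sB$. By Proposition \ref{prop:compact}(2), $\sB$ contains all compact objects of $\sA'^\vee$. Taking colimits in the first variable, we get
\begin{equation}\label{eq:ff}
\Hom(X',X)\simeq\Hom(\Upsilon X',\Upsilon X)\qquad\text{for all }X'\in\sA'^\vee,\ X\in\sB .
\end{equation}

\begin{prop}\label{prop:balanced}
If $c\notin\QQ$, or if $c=a/b$ with $a,b\ge a_0$, then $\Phi$ is an equivalence.
\end{prop}

\begin{proof}
By Propositions \ref{prop:compact} and \ref{prop:gen}, the thick closure of $\ell_1(\sT_\hbar)$ consists of all compact objects of $\sA$. Lemma \ref{lem:formal}, applied to \eqref{eq:lp}, defines $\Psi$ on these. Extend it continuously to $\Psi\colon\sA\to\sA'^\vee$. Then $\Upsilon\Psi\simeq\coeff$, and so $\Upsilon\Psi\Phi\simeq\Upsilon$.

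For $X\in\sB$, this isomorphism comes from a map $\Psi\Phi X\to X$, by \eqref{eq:ff}. Proposition \ref{prop:gen} for the level $1/c$ says that $\Upsilon$ is conservative. So the map is an isomorphism, and $\Psi\Phi$ preserves $\sB$. Since $\Upsilon$ is fully faithful there, $\Psi\Phi\simeq\id$ as functors on $\sB$, and by continuity on $\sA'^\vee$.

Thus $\Phi$ has a continuous left inverse. By symmetry so does $\Phi'$. Dualizing, $\Phi$ has a right inverse as well.
\end{proof}

\begin{prop}\label{prop:large}
If $c=a/b>N$ and $a\ge a_0$, then $\Phi$ is an equivalence.
\end{prop}

\begin{proof}
Let $\sB_0$ be the thick closure of $p_1(\sT_\hbar)$. By Lemma \ref{lem:formal} and Propositions \ref{prop:compact}, \ref{prop:gen} and \ref{prop:qloc}(2), $\Phi$ identifies $\sB_0$ with the compact objects of $\sA$. So it suffices to show that the objects of $\sP_\hbar$, at $\hbar=1$, are compact generators of $\sA'^\vee$.

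This statement involves only the second factor. By Lemma \ref{lem:twist}, tensoring by $\cL$ makes it equivalent to the same statement with $1/c$ replaced by $1/c+1$. This replaces $c$ by $a/(a+b)$ and $d$ by $d-w$. For these values $\Phi$ is an equivalence by Proposition \ref{prop:balanced}. It takes the objects in question to the compact generators $\ell_1(\sT_\hbar)$, which proves the statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kernel}]
Put $a_1=Na_0$. If $\max(a,b)\ge a_1$, then either $a,b\ge a_0$, or Proposition \ref{prop:large} applies to one of $c$ and $1/c$. So $\Phi$ is an equivalence in all the stated cases. The map $d\mapsto-cd$ is a bijection between the components of $\Bun$ that carry objects of level $c$ and those that carry objects of level $1/c$. We conclude by \eqref{eq:center} and the self-duality of $\sD(B\Gm)$.
\end{proof}

\subsection{The modular group}\label{ss:mod}
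Write $\sD_x$ for $\sD_x(\Bun)$. It depends only on $x$ modulo $\ZZ$. For irrational $x$ it is the category of modules on a quasi-compact stack, so $\sD_x^\vee\simeq\sD_{-x}$. In this case Theorem \ref{thm:main} follows from Theorem \ref{thm:kernel}. From now on the levels are rational.

\begin{lem}\label{lem:neg}
If $\sD_x\simeq\sD_y$, then $\sD_{-x}\simeq\sD_{-y}$.
\end{lem}

\begin{proof}
Consider two families of subcategories of $\sD_x$. The first consists of the kernels of the restrictions $j_U^*$ to quasi-compact opens. The second consists of the right orthogonals of compact objects. By Proposition \ref{prop:compact}(2), every member of either family contains a member of the other. The second family is intrinsic to $\sD_x$.

The right orthogonal of $\ker j_U^*$ is $j_{U*}\sD_x(U)$. So the directed system of these subcategories is intrinsic up to cofinality, and so is its colimit $\sD_{x,\mathrm{co}}$ among cocomplete categories. The category of continuous functors $\sD_{x,\mathrm{co}}\to\Vect$ is $\lim_U\sD_x(U)^\vee=\lim_U\sD_{-x}(U)=\sD_{-x}$.
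\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:main}]
For coprime $a,b>0$ let $S(a,b)$ be the statement $\sD_{a/b}\simeq\sD_{b/a}^\vee$. It holds when $\max(a,b)\ge a_1$. For $x\in\QQ$ let $R(x)$ be the statement $\sD_x^\vee\simeq\sD_{-x}$.

Put $y=b/(a+b)$, so that $-y\equiv a/(a+b)$ modulo $\ZZ$. The statements $S(a+b,b)$ and $S(a+b,a)$ say that
\[
\sD_{a/b}\simeq\sD_y^\vee\qquad\text{and}\qquad\sD_{b/a}^\vee\simeq\sD_{-y}.
\]
So whenever these two hold,
\begin{equation}\label{eq:triangle}
S(a,b)\iff R\bigl(b/(a+b)\bigr).
\end{equation}
If $a+b\ge2a_1$, all three statements $S$ are known. Hence $R(y)$ holds for every $y$ with denominator $\ge2a_1$.

Now let $x$ be arbitrary. Choose $a/b\equiv x$ modulo $\ZZ$ with $a\ge2a_1$, and put $y=b/a$. Then $\sD_x\simeq\sD_y^\vee\simeq\sD_{-y}$. Lemma \ref{lem:neg} gives $\sD_{-x}\simeq\sD_y\simeq\sD_x^\vee$. So $R(x)$ holds for all $x$.

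By \eqref{eq:triangle} and descending induction on $a+b$, the statement $S(a,b)$ holds for all $a,b$. Therefore $\sD_c\simeq\sD_{1/c}^\vee\simeq\sD_{-1/c}$ for every rational $c>0$. For $c<0$, apply this to $-1/c$.
\end{proof}

\end{document}
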